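# Mixed Charge Ensembles on the Line: Segregation and Universality at the Edge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study log-gases on the line made of finitely many species of positive charges, at any inverse temperature $\beta$, in a class of polynomial potentials that contains the convex ones. If the smallest charge $e_1$ is present in positive proportion, it expels every other species from the edge, and the extreme particles converge to the Airy process with parameter $\beta e_1^2$. For two species we find the exact exponent of the number of light particles at which one Tracy–Widom law gives way to the other, and we locate the right-most particle of the displaced species. In the solvable ensemble of Rider, Sinclair and Xu, the edge passes from GSE to GOE statistics at fugacity $N^{1/6}$.

## 1 Introduction

Fix $\beta>0$ and charges $0<e_1<\dots<e_S$. Place $n_a$ particles of charge $e_a$ on the line. There are $n=\sum n_a$ particles, of total charge $N=\sum n_ae_a$. List the positions as $x_1>\dots>x_n$ and let $q_k$ be the charge at $x_k$. We call $k$ the *rank* of the particle and $\mathbf q=(q_1,\dots,q_n)$ the *word* of the state. In an external potential $V$ the energy is
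$$H=-\sum_{j\ne k}q_jq_k\log|x_j-x_k|+N\sum_kq_kV(x_k),$$
and the Boltzmann factor is
$$e^{-\beta H/2}=\prod_{j<k}(x_j-x_k)^{\beta q_jq_k}\prod_ke^{-\beta Nq_kV(x_k)/2}.\tag{1.1}$$
Let $Z(\mathbf q)$ be the integral of (1.1) over $x_1>\dots>x_n$. In the *mixed charge ensemble*, each arrangement $\mathbf q$ of the given charges has probability proportional to $Z(\mathbf q)$. Given $\mathbf q$, the positions have density $e^{-\beta H/2}/Z(\mathbf q)$.

For one species this is a $\beta$-ensemble, whose edge is well understood. Ramírez, Rider and Virág [12] found the limit in the Gaussian case. Its universality was proved in [1, 2, 10], and a recent approach through loop equations is in [3].

For mixtures, the exact results rely on special algebraic structure. Charges one and two at $\beta=1$ form a Pfaffian point process. Forrester solved this model on the circle (see [6], and [15] for a version with fugacity). Rider, Sinclair and Xu [13] solved it on the line and found its global behavior, with further developments in [5, 7]. They left the edge, and the right-most particle of each species, for later work. For general integer charges there are formulas for the partition function [16, 17]. We know of no earlier edge limit for a mixture.

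Here we study the edge for arbitrary real charges and arbitrary temperature. The mechanism is easy to describe informally. A particle of charge $q$ in a region of spacing $\ell$ contributes about $(1-\beta q^2/2)\log\ell$ to $\log Z$. Per unit charge the coefficient is $1/q-\beta q/2$, which decreases in $q$. The spacing is largest at the edge, so light particles are drawn there. This effect is of lower order than the energy that determines the charge density, and most of our work goes into measuring it.

## 2 Statement of results

Let $\omega$ and $\sigma$ be the arcsine and semicircle laws on $[-2,2]$. Put
$$f[x,y]=\frac{f(x)-f(y)}{x-y},\qquad \mathcal Tf(x)=\int f[x,y]\,d\omega(y).$$
Throughout, $V$ is a real polynomial of even degree $d\ge2$ with positive leading coefficient, such that
$$\int V'd\omega=0,\qquad\int xV'd\omega=2,\qquad r:=\mathcal TV'>0\ \text{ on }\mathbb R.\tag{2.1}$$
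Its equilibrium measure is then $\mu=r\sigma$. The harmonic potential $x^2/2$ has $r=1$. Every convex polynomial of degree at least two satisfies (2.1) after an affine change of variable.

Let $\mathsf a_1^{(\beta)}>\mathsf a_2^{(\beta)}>\cdots$ be the Airy$_\beta$ process, that is, the negatives of the eigenvalues of the stochastic Airy operator. By [12, Theorem 1.1], for unit charges and $V=x^2/2$,
$$\big(n^{2/3}(x_k-2)\big)_{k\ge1}\to(\mathsf a_k^{(\beta)})_{k\ge1}\tag{2.2}$$
in finite-dimensional distributions. The law of $\mathsf a_1^{(\beta)}$ is the Tracy–Widom law of index $\beta$.

Our statements concern any sequence of populations with $N\to\infty$. We say that **the edge is of type $e$** if both of the following hold.

- For some $\alpha>0$, with probability tending to one, the first $N^\alpha$ particles all have charge $e$.
- In finite-dimensional distributions,
$$\Big(\big(r(2)N/e\big)^{2/3}(x_k-2)\Big)_{k\ge1}\to\big(\mathsf a_k^{(\beta e^2)}\big)_{k\ge1}.\tag{2.3}$$

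### 2.1 The species at the edge

**Theorem 2.1.** *There is $\epsilon_0>0$, depending only on $\beta$ and the charges, such that the edge is of type $e_1$ whenever $n_1\ge N^{1-\epsilon_0}$.*

For two species we can say how many light particles are needed. Write $L=n_1$, $M=n_2$, and
$$\kappa_1=\frac{e_2-e_1}3\Big(\frac1{e_1}+\frac{\beta e_2}2\Big),\qquad\kappa_2=\frac{e_2-e_1}3\Big(\frac1{e_2}+\frac{\beta e_1}2\Big).$$

**Theorem 2.2.** *Let $S=2$ and $\epsilon>0$.*

1. *If $L\ge N^{\max(1-\kappa_2,0)+\epsilon}$, the edge is of type $e_1$.*
2. *If $L\le N^{1-\kappa_2-\epsilon}$, the edge is of type $e_2$.*

At low temperature $\kappa_2\ge1$, and then any positive power of $N$ light particles takes over the edge. We do not treat the remaining window $L=N^{\max(1-\kappa_2,0)+o(1)}$.

### 2.2 The right-most particle of the other species

In the next two statements, $o(1)$ tends to zero in probability.

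**Theorem 2.3.** *Let $S=2$ and $\epsilon>0$.*

1. *If $L,M\ge\epsilon N$, the right-most particle of charge $e_2$ is at $2-N^{-\frac{2}{3(1+\kappa_1)}+o(1)}$.*
2. *If $N^\epsilon\le L\le N^{1-\kappa_2-\epsilon}$, the right-most particle of charge $e_1$ is at $2-L^{-\frac2{3(1-\kappa_2)}+o(1)}$.*

The ensemble of [13] has $\beta=1$, charges $1$ and $2$, $V=x^2/2$, and positions $y=\sqrt{N/2}\,x$. Its total charge $N$ is even, and $L$ is random, weighted by a fugacity $X^L$. Here $\kappa_1=2/3$ and $\kappa_2=1/3$.

**Corollary 2.4.** *In that ensemble let $X=N^\xi$, and let $y_1$ be the right-most position.*

1. *If $\xi<1/6$, the edge is of type $2$, and $2^{-1/6}N^{1/6}(y_1-\sqrt{2N})\to\mathsf a_1^{(4)}$.*
2. *If $\xi>1/6$, the edge is of type $1$, and $2^{1/2}N^{1/6}(y_1-\sqrt{2N})\to\mathsf a_1^{(1)}$.*
3. *If $-1/2<\xi<1/6$, the right-most charge one particle is at $\sqrt{2N}-N^{-\xi+o(1)}$.*

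For $X=1$, the last statement agrees with the uniform density of the charge one particles found in [13].

## 3 Ensembles with a prescribed word

We first freeze the word and then compare different words. In this section a word is any $\mathbf q\in[e_1,e_S]^n$ with sum $N$, and the positions have density $e^{-\beta H/2}/Z(\mathbf q)$. We write $\|\cdot\|_p$ for the corresponding $L^p$ norm. Constants may depend on $\beta,V,e_1,e_S$ and $p$, but never on the word. We always take $N$ large.

### 3.1 Rigidity

Put
$$\rho=\sum_kq_k\delta_{x_k},\quad\nu=\rho-N\mu,\quad s(z)=\frac1N\int\frac{d\rho(x)}{x-z},\quad m(z)=\int\frac{d\mu(x)}{x-z}.$$
Define $\gamma(\tau)\in[-2,2]$ by $N\mu((\gamma(\tau),\infty))=\tau$, and set
$$Q_k=q_1+\dots+q_k,\quad\gamma_k=\gamma(Q_k-q_k/2),\quad\hat k=\min(k,n+1-k),\quad\ell_k=N^{-2/3}\hat k^{-1/3}.$$
Finally let $\Theta=\max_k(|x_k|-2)_+/\ell_k$ and $g_k=\min_{j\ne k}|x_j-x_k|$.

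**Theorem 3.1.** *There is $\eta_0>0$ such that, for every $p\ge1$:*

1. *$\|s(z)-m(z)\|_p\le C/(N\eta)$ for $z=E+\mathrm i\eta$ with $|E|\le2$ and $0<\eta\le\eta_0$;*
2. *$\|\Theta\|_p\le C$;*
3. *$\|\nu((y,\infty))\|_p\le C\log N$ for all real $y$, and $\|x_k-\gamma_k\|_p\le C\ell_k\log N$;*
4. *$\|\log^+(\ell_k/g_k)\|_p\le C\log\log N$.*

The proofs of the first two parts follow the moment method of Bourgade, Mody and Pain [4], who treat one species. That method turns out to be insensitive to the charges.

### 3.2 The edge sees only the beginning of the word

**Theorem 3.2.** *Fix $\alpha>0$ and $e$. Then (2.3) holds along any sequence of words whose first $\lfloor N^\alpha\rfloor$ letters equal $e$.*

As in [2], we condition on the particles away from the edge. We then trap the remaining particles between two translates of one fixed gas by stochastic monotonicity. This is a static relative of the coupling arguments in [11].

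### 3.3 The cost of an exchange

Split the ranks into the halves $k\le n/2$ and $k>n/2$. Put $\hat Q_k=Q_k$ on the first half and $\hat Q_k=q_k+\dots+q_n$ on the second. Let $\mathcal I(i)$ be the set of $k$ in the same half as $i$ with $\hat k>\hat i$. Then
$$\sum_{k\in\mathcal I(i)}q_k/\hat Q_k=\log(N/\hat i)+O(1).\tag{3.1}$$
For charges $e<e'$ define
$$\kappa(q)=\frac{e'-e}3\Big(\frac1q+\frac\beta2(e+e'-q)\Big),\qquad\Psi_i=\sum_{k\in\mathcal I(i)}\kappa(q_k)\frac{q_k}{\hat Q_k}.$$

**Theorem 3.3.** *Suppose $q_i=e'$ and $q_j=e$, and let $\mathbf q'$ be $\mathbf q$ with these two letters exchanged. Then*
$$\log\frac{Z(\mathbf q')}{Z(\mathbf q)}=\Psi_i-\Psi_j+O\big((\log N)^{2/3}\big).$$

For two species, $\kappa(e_a)=\kappa_a$. With three or more, $\kappa(q)$ can be negative when $q$ is much larger than $e'$. The proof of Theorem 2.1 therefore removes the species from the edge one at a time, heaviest first.

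## 4 Proofs

### 4.1 The loop equation

Put $c_k=1-\beta q_k^2/2$. By the classical formulas for $\mu$,
$$b(z):=2m(z)+V'(z)=r(z)\sqrt{z^2-4}.$$
The function
$$\zeta(x)=\tfrac12V(x)-\int\log|x-y|\,d\mu(y)-C_V$$
vanishes on $[-2,2]$ for a suitable constant $C_V$. Elsewhere $\zeta'=b/2$, so $\zeta$ is positive and grows like $|x|^d$. The square-root decay of $\mu$ gives
$$|\gamma(\tau)-\gamma_k|\le C\ell_k(1+|\tau-Q_k|),\qquad N\ell_k|b(\gamma_k+\mathrm i\ell_k)|\asymp1.\tag{4.1}$$
Our hypotheses are invariant under $x\mapsto-x$, and we use this without comment.

The density vanishes at collisions. So for smooth $G$ which, together with its gradient, grows at most polynomially,
$$\mathbb E[\partial_kG+\beta q_kF_kG]=0,\qquad F_k=\sum_{j\ne k}\frac{q_j}{x_k-x_j}-\frac N2V'(x_k).\tag{4.2}$$
Let $\Xi\psi(x)=\int\psi[x,y]\,d\mu(y)-\frac12V'(x)\psi(x)$, and note that $\mu(\Xi\psi)=\frac12\mu(V'\psi)$. Apply (4.2) to $G\psi(x_k)$, sum over $k$, and expand around $N\mu$. This gives the loop equation (compare [8])
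$$\mathbb E\Big[G\Big(\beta N\nu(\Xi\psi)+\frac\beta2\iint\psi[x,y]\,d\nu\,d\nu+\sum_kc_k\psi'(x_k)\Big)+\sum_k\psi(x_k)\partial_kG\Big]=0.\tag{4.3}$$

Let $\Xi_0$ be the operator $\Xi$ for $V=x^2/2$. Then $\Xi_0\mathcal Tf=-\frac12(f-\omega(f))$. This is checked directly for $f=1/(x-z)$ and extends to smooth $f$ by approximation. In particular $\Xi_0r=-V'/2$, from which $\Xi\psi=\Xi_0(r\psi)$. Hence
$$\psi=-2\mathcal Tf/r\quad\text{solves}\quad\Xi\psi=f-\omega(f)\ \text{ on }\mathbb R.\tag{4.4}$$

### 4.2 Global fluctuations

**Lemma 4.1.** *There is $j_0$ such that $\|\nu(f)\|_p\le C$ for all smooth $f$ satisfying $|f^{(j)}(x)|\le(1+|x|)^{d-7/4}$ for $0\le j\le j_0$.*

*Proof.* We first get a crude bound by splitting the energy, as in [14]. Let $\hat\nu(\xi)=\nu(e^{\mathrm i\xi x})$, $I=\mu(V)-\iint\log|x-y|\,d\mu\,d\mu$, and
$$D^2=-\iint\log|x-y+\mathrm i/N|\,d\nu\,d\nu=\int_0^\infty e^{-\xi/N}|\hat\nu(\xi)|^2\frac{d\xi}\xi.$$
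Replacing $\log|x-y|$ by $\log|x-y+\mathrm i/N|$ lowers $H$ and changes the potential of $\mu$ by $O(1/N)$. Restoring the diagonal terms costs $O(N\log N)$. Thus
$$H\ge N^2I+D^2+2N\rho(\zeta)-CN\log N.$$

Next choose the $x_k$ independently, with laws $N\mu/q_k$ restricted to $[\gamma(Q_k),\gamma(Q_{k-1})]$. The mean of $H$ is then at most $N^2I$, because the omitted self-energies are positive. The joint density is at most $(CN)^n$. Jensen's inequality gives $\log Z\ge-\beta N^2I/2-CN\log N$. Therefore $\mathbb E\exp\frac\beta2(D^2+N\rho(\zeta))\le e^{CN\log N}$, and
$$\|D^2+N\rho(\zeta)\|_p\le CN\log N.\tag{4.5}$$

By Cauchy–Schwarz on frequencies below $N$, and $|\hat\nu|\le2N$ above, $|\nu(g)|\le C\|g\|_{H^2}(D+1)$. At most $C\rho(\zeta)$ particles lie outside $[-3,3]$. Cutting off $e^{\mathrm i\xi x}$, we obtain for every $p$
$$\|\hat\nu(\xi)\|_p\le CB(1+|\xi|)^a,\tag{4.6}$$
with $B=N^{2/3}$ and $a=2$.

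Now suppose (4.6) holds for some $B,a$ and all $p$. Let $f$ be real and as in the lemma, with $j_0\ge2a+4$, and take $\psi$ from (4.4). Its derivatives of order less than $j_0$ are $O((1+|x|)^{-3/4})$, so $\psi$ is bounded in $H^{j_0-1}$. Write $\psi[x,y]=\int_0^1\psi'(tx+(1-t)y)\,dt$ and use Fourier inversion. This gives $\|\iint\psi[x,y]\,d\nu\,d\nu\|_p\le CB^2$. Also $\|\rho(|\psi f'|)\|_p\le CN$ by (4.5).

With $G=\nu(f)^{2p-1}$ and $u=\|\nu(f)\|_{2p}$, (4.3) and Hölder's inequality give
$$Nu^{2p}\le C(B^2+N)u^{2p-1}+CNu^{2p-2}.$$
So $u\le C(1+B^2/N)$. Applied to sines and cosines, this yields (4.6) with $B=N^{1/3}$ and a larger $a$. A second application proves the lemma. ∎

### 4.3 Proof of Theorem 3.1

Let $z=E+\mathrm i\eta$ with $E\in\mathbb R$ and $0<\eta\le\eta_0$. For small $\eta_0$ we have
$$|b|\asymp(1+|z|)^{d-2}|z^2-4|^{1/2}.$$
Also $\Im V'(z)\ge-C\eta$, and $\Im V'(z)\ge0$ for large $|E|$. Put
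$$\tilde m=m-b=-m-V',\qquad P=(s-m)(s-\tilde m),\qquad\Delta=N^{-1}\nu(V'[\cdot,z]).$$
Taking $\psi(x)=1/(x-z)$ in (4.3) gives
$$\mathbb E[G(P+\Delta)]=\frac2{\beta N^2}\,\mathbb E\sum_k\Big[\frac{\partial_kG}{x_k-z}-\frac{c_kG}{(x_k-z)^2}\Big].\tag{4.7}$$
By Lemma 4.1, $\|\Delta\|_p\le C(1+|z|)^{d-2}/N$.

Take $G=|P|^{2p-2}\bar P$. We have $|\partial_kP|\le C|2s+V'|/(N|x_k-z|^2)$ and $\sum_k|x_k-z|^{-2}\le CN\Im s/\eta$. Hölder's inequality then gives
$$\|P\|_{2p}\le C\|\Delta\|_{2p}+\frac C{N\eta}\big\|\Im s+(|2s+V'|\,\Im s)^{1/2}\big\|_{2p}.$$
Let $v=\min(|s-m|,|s-\tilde m|)$ and $\iota=\max(\Im m,\Im\tilde m)\le C|b|$. Then
$$|P|\ge cv(v+|b|),\qquad|2s+V'|\le2v+|b|,\qquad\Im s\le v+\iota.$$
With $u=\|v\|_{2p}$ it follows that
$$u\le\frac C{N|z^2-4|^{1/2}}+\frac C{N\eta}\Big(\frac{u+\iota}{u+|b|}\Big)^{1/2}\le\frac C{N\eta}.\tag{4.8}$$

**Part 1.** For $|E|\le2$ we have $\Im m\ge c|b|$. After decreasing $\eta_0$, this gives $\Im\tilde m\le-c|b|/2$. Since $\Im s\ge0$, we get $|s-\tilde m|\ge c|b|/2$, and so $|s-m|\le Cv$. Now use (4.8).

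**Part 2.** Take $\eta=N^{-2/3}$ and $E=2+j\eta$ with $j\ge1$. Then $|b|\ge cj^{1/2}N^{-1/3}$ and $\iota\le Cj^{-1/2}N^{-1/3}$. Insert $u\le CN^{-1/3}$ in the middle expression of (4.8). We find
$$\|N\eta\,\Im s\|_p\le C(1+j)^{-1/4},$$
which also holds for $j=0$ by Part 1.

The number $\mathcal N_j$ of particles in $[E,E+\eta)$ is at most $CN\eta\,\Im s$. It is an integer and $p$ is arbitrary, so each of its moments decays faster than any power of $j$. If $x_k>2$, then
$$(x_k-2)/\ell_k\le k(x_k-2)/\eta\le\sum_{j\ge0}(j+1)\mathcal N_j.$$
The same argument applies at $-2$.

**Part 3.** Let $\Phi(z)=\int\log(z-x)\,d\nu(x)$, so that $\Phi'=-N(s-m)$. Lemma 4.1 gives $\|\Phi(E+\mathrm i\eta_0)\|_p\le C$ for $|E|\le2$. By Part 1, $\|\Phi(E+\mathrm iN^{-2})\|_p\le C\log N$. Moreover,
$$|\arg(E+\mathrm iN^{-2}-x)-\pi1_{x>E}|\le\pi1_{|x-E|\le1/N}+1/N.$$
Hence $\Im\Phi(E+\mathrm iN^{-2})$ differs from $\pi\nu((E,\infty))$ by at most $C+C\,\Im s(E+\mathrm i/N)$. This proves the first bound on $[-2,2]$, and monotonicity extends it to the line.

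Suppose $x_k>\gamma_k+Ct\ell_k$ with $t\ge1$ and $C$ large. By (4.1), if $t\le Q_k$ then $\nu((\gamma(Q_k-t),\infty))\ge t$, and if $t>Q_k$ then $\Theta\ge t$. This and its mirror image prove the second bound.

**Part 4.** Fix $i<n$. Let $\ell=\ell_i$, $z=\gamma_i+\mathrm i\ell$, and $u(x)=|x-z|/\ell\ge1$. Put
$$\Lambda=1+N\ell\big(|s(z)+V'(z)/2|+\Im s(z)\big).$$
By Part 1 and (4.1), $\Lambda$ has bounded moments. We will use
$$\sum_ku(x_k)^{-2}\le C\Lambda,\qquad|y-z|\le2u(x)\,|y-x-\mathrm i\ell|\quad(x,y\in\mathbb R).\tag{4.9}$$
Let $h(t)=\ell^2/(t(t^2+\ell^2))$. Then
$$F_k=-N\big(\Re s(x_k+\mathrm i\ell)+\tfrac12V'(x_k)\big)+\sum_{j\ne k}q_jh(x_k-x_j).$$
By (4.9), $N|s(x+\mathrm i\ell)-s(z)|\le Cu(x)^2\Lambda/\ell$. Since $N\ell^2\le1$, the first term of $F_k$ is at most $Cu(x_k)^d\Lambda/\ell$ in modulus.

Let $\varphi=u^{-d-2}$, so that $|(\log\varphi)'|\le C/\ell$. Apply (4.2) with $G=\varphi(x_k)$ and sum over $k\le i$. The terms containing $\varphi'$ or the first term of $F_k$ total at most $C\Lambda^2/\ell$. Because $h$ is odd, the pairs $j,k\le i$ contribute at most
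$$C\sum_{j\neq k}|\varphi(x_j)-\varphi(x_k)|\,|h(x_j-x_k)|\le\frac C\ell\sum_{j,k}\frac{\varphi(x_k)\,\ell^2}{(x_j-x_k)^2+\ell^2}\le\frac{C\Lambda^2}\ell,$$
again by (4.9). The pairs $k\le i<j$ all contribute positively. Keeping only one of them gives $\mathbb E[\varphi(x_i)\,\ell\,h(x_i-x_{i+1})]\le C$, and so
$$\mathbb E\big[u(x_i)^{-d-2}\,\ell/(x_i-x_{i+1})\big]\le C.$$
Part 3 gives $\|\log u(x_i)\|_p\le C\log\log N$. Together with $(\log^+y)^p\le Cy$, this proves Part 4. ∎

### 4.4 Proof of Theorem 3.2

We use the continuous Holley inequality [9]. Suppose probability densities on $\mathbb R^K$ satisfy $f_1(u\wedge v)f_2(u\vee v)\ge f_1(u)f_2(v)$. Then $f_1\preceq f_2$, meaning that every bounded increasing function has at least as large a mean under $f_2$ as under $f_1$.

For an interval $I$ and a function $w$ on it, let $\Pi(I,w)$ be the law on $I^K$ with density proportional to
$$\prod_{j<k}(u_j-u_k)_+^{\beta e^2}\prod_k\exp\Big(\beta e^2\int^{u_k}w\Big).$$
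Each factor $(u_j-u_k)_+$ is log-supermodular. Therefore
$$\Pi(I_1,w_1)\preceq\Pi(I_2,w_2)\tag{4.10}$$
whenever the endpoints of $I_1$ are at most those of $I_2$, and $w_1\le w_2$ on $I_1\cap I_2$.

We may assume $\alpha\le1/20$. Set
$$K=\lfloor N^\alpha\rfloor,\quad T=N^{1/4},\quad\varepsilon=K^{-1/6},\quad t(\tau)=(3\pi\tau/2)^{2/3},\quad A=t(K).$$
Let $\lambda=(r(2)N/e)^{2/3}$ and $u_k=\lambda(x_k-2)$. For $0<\tau\le N/e$, put $u(\tau)=u_k$ when $Q_{k-1}<e\tau\le Q_k$. Its deterministic counterpart satisfies
$$\bar u(\tau):=\lambda(\gamma(e\tau)-2)=-t(\tau)\big(1+O((\tau/N)^{2/3})\big),\qquad-\bar u(\tau)\asymp\tau^{2/3}.$$

By Theorem 3.1, with probability tending to one, $u_1<A$ and $|x_k-\gamma_k|\le K^{1/12}\ell_k$ for all $k>K$. Condition on this event and on $(x_k)_{k>K}$. The law of $(u_1,\dots,u_K)$ is then $\Pi((u_{K+1},A),W)$, where
$$W(u)=\int_K^{N/e}\frac{d\tau}{u-u(\tau)}-\frac N{2e\lambda}V'(2+u/\lambda).$$

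For $K<\tau\le T$ we have
$$|u(\tau)+t(\tau)|\le CK^{-1/4}+CN^{-1/3}\le\varepsilon/2.\tag{4.11}$$
In particular $|u_{K+1}+A|\le\varepsilon/2$.

For $\tau>T$ we have $|u(\tau)-\bar u(\tau)|\le A$. So for $|u|\le2A$, we may replace $u-u(\tau)$ by $-\bar u(\tau)$ on this range, and $V'(2+u/\lambda)$ by $V'(2)$, at a cost $O(AT^{-1/3})$. The identity $b(2)=0$ says that
$$\int_0^{N/e}\frac{d\tau}{-\bar u(\tau)}=\frac N{2e\lambda}V'(2).$$
Hence
$$W(u)=\int_K^T\frac{d\tau}{u-u(\tau)}-\int_0^T\frac{d\tau}{t(\tau)}+O(AT^{-1/3}+TN^{-2/3}),\tag{4.12}$$
and the error is $o(K^{-1/2})$.

For $u>-A$ define
$$w(u)=\int_K^T\frac{d\tau}{u+t(\tau)}-\int_0^T\frac{d\tau}{t(\tau)}.$$
On $(-A,2A)$ we have $-w'\ge cK^{-1/3}$. A shift by $\varepsilon/2$ thus changes $w$ by at least $cK^{-1/2}$, which exceeds the error in (4.12). Together with (4.11), this gives
$$W(u)\le w(u-\varepsilon)\ \text{ on }(-A+\varepsilon,A),\qquad W(u)\ge w(u+\varepsilon)\ \text{ on }(u_{K+1},A-\varepsilon).$$
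By (4.10), the conditional law lies between the translates by $-\varepsilon$ and $+\varepsilon$ of $\Pi((-A,A),w)$. This last law depends neither on $V$ nor on the rest of the word.

The same argument, with the same $K$ and $T$, applies to $\lfloor N/e\rfloor$ particles of charge $e$ in the potential $x^2/2$. These form a Gaussian ensemble with parameter $\beta e^2$. So any bounded increasing Lipschitz function of $u_1,\dots,u_k$, with $k$ fixed, has the same mean in both ensembles up to $O(\varepsilon)+o(1)$. Such functions determine convergence in distribution, and (2.2) finishes the proof. ∎

### 4.5 Proof of Theorem 3.3

With the factor $N$ in (1.1) held fixed,
$$\frac{\partial\log Z}{\partial q_i}=\beta\,\mathbb EU_i,\qquad U_i=\sum_{k\ne i}q_k\log|x_i-x_k|-\frac N2V(x_i).$$
We compute $\mathbb EU_i$ in two lemmas. By symmetry assume $i\le n/2$. Put $\ell=\ell_i$ and $z_*=\gamma_i+\mathrm i\ell\log N$, and recall $\Phi$ from Section 4.3.

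**Lemma 4.2.** $\mathbb EU_i=-NC_V-q_i\log\ell+\mathbb E\,\Re\Phi(z_*)+O((\log N)^{2/3})$.

*Proof.* For $j\in\mathbb Z$ let $w_j=E_j+\mathrm i\ell$, where $E_j$ is the point of $[-2,2]$ nearest to $\gamma_i+j\ell$. Let $J=\lfloor(x_i-\gamma_i)/\ell\rfloor$ and $w=w_J$. Then
$$\|J\|_p\le C\log N,\qquad\ell\le|x_i-w|\le(2+\Theta)\ell.$$
For $k\ne i$ put $v_k=(x_i-w)/(w-x_k)$, so that $|1+v_k|=|x_i-x_k|/|w-x_k|$. Treating $|v_k|\le1/2$ and $|v_k|>1/2$ separately gives
$$\big|\log|1+v_k|-\Re v_k\big|\le C|v_k|^2\big(1+\log^+(|x_i-w|/g_i)\big).$$
Furthermore,
$$\sum_{k\ne i}q_kv_k=q_i-N(x_i-w)s(w),\qquad\sum_{k\ne i}q_k|v_k|^2\le(2+\Theta)^2N\ell\,\Im s(w).$$
Expand $V(x_i)$ to first order about $w$, and note that $s+V'/2=(s-m)+b/2$. Integrating $b/2$ from $E_J$ to $w$ also gives
$$\int\log|w-y|\,d\mu(y)-\tfrac12\Re V(w)=-C_V+O(\ell|b(w)|).$$
Altogether, $|U_i+NC_V+q_i\log\ell-\Re\Phi(w)|$ is at most
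$$C(2+\Theta)^{d+1}\big(1+\log^+(\ell/g_i)\big)\big(1+N\ell|s(w)-m(w)|+N\ell|b(w)|\big).\tag{4.13}$$
By (4.1), $N\ell|b(w)|\le C(1+|J|)^{1/2}$.

It remains to handle the randomness of $w$. Put
$$Y_j=N\ell|s(w_j)-m(w_j)|+|\Phi(w_j)-\Phi(z_*)|.$$
Join $w_j$ to $z_*$ by going up to height $\min(\eta_0,\ell(|j|+\log N))$, then across, then down. Theorem 3.1(1) along this path gives
$$\|Y_j\|_p\le C(\log(2+|j|)+\log\log N).$$
For $p>4$, summing $p$-th moments shows that $\sup_jY_j(1+|j|)^{-1/4}$ has $L^p$ norm $O(\log\log N)$. Hence $\|Y_J\|_p\le C(\log N)^{1/4}\log\log N$. Hölder's inequality in (4.13), with Theorem 3.1(2) and (4), proves the lemma. ∎

**Lemma 4.3.** $\displaystyle\mathbb E\,\Re\Phi(z_*)=-\frac1{3\beta}\sum_{k\in\mathcal I(i)}\frac{c_k}{Q_k}+O(\log\log N)$.

For one species, this logarithmic shift appears in [4].

*Proof.* Let $\theta(\tau)=c_k/q_k$ on $(Q_{k-1},Q_k]$, and let $\vartheta(y)=\theta(N\mu((y,\infty)))$. Then
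$$\sum_{k:\,x_k>y}c_k-N\int_y^\infty\vartheta\,d\mu=\int_{N\mu((y,\infty))}^{\rho((y,\infty))}\theta(\tau)\,d\tau.$$
By Theorem 3.1(3) this has $L^1$ norm $O(\log N)$. Integrating by parts, for $z=\gamma_i+\mathrm i\eta$ we get
$$\frac1N\,\mathbb E\sum_k\frac{c_k}{(x_k-z)^2}=\int\frac{\vartheta\,d\mu(y)}{(y-z)^2}+O\Big(\frac{\log N}{N\eta^2}\Big).$$
Since $P=b(s-m)+(s-m)^2$, equation (4.7) with $G=1$ yields
$$N\,\mathbb E(s-m)=-\frac2{\beta b(z)}\int\frac{\vartheta\,d\mu(y)}{(y-z)^2}+O\Big(\frac1{|b|}+\frac{\log N}{N\eta^2|b|}\Big).$$

Integrate from $z_*$ to $\gamma_i+\mathrm i\eta_0$, where $\Phi$ is bounded in mean. By (4.1) the error terms contribute $O(1)$. Replacing $r(y)/r(z)=1+O(|y-z|)$ by $1$ costs at most $C\int_0^1\eta^{-1/2}\log(2/\eta)\,d\eta$. Extending the path to infinity also costs $O(1)$. Thus
$$\mathbb E\,\Re\Phi(z_*)=-\frac2\beta\int\vartheta\mathcal J\,d\sigma+O(1),\qquad\mathcal J(y)=\Re\int_{z_*}^{\gamma_i+\mathrm i\infty}\frac{dz}{\sqrt{z^2-4}\,(z-y)^2}.\tag{4.14}$$

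Write $y=2\cos\phi$, $z=2\cosh t$, and $z_*=2\cosh(t_*+\mathrm i\phi_*)$ with $t_*>0$. Since $i\le n/2$, the angle $\phi_*\in(0,\pi)$ stays away from $\pi$. Using
$$\frac1{z-y}=\frac1{\sin\phi}\sum_{l\ge1}e^{-lt}\sin l\phi,$$
we obtain $\mathcal J=\partial_y(g/\sin\phi)$, and so
$$\mathcal J\,d\sigma=\frac1\pi(g\cot\phi-g')\,d\phi.$$
Here
$$g(\phi)=\sum_{l\ge1}\frac{e^{-lt_*}\cos l\phi_*\sin l\phi}l=\frac14\int_{\phi_*-\phi}^{\phi_*+\phi}\mathcal P(u)\,du-\frac\phi2,$$
and $\mathcal P(u)=1+2\sum_{l\ge1}e^{-lt_*}\cos lu$ is the Poisson kernel.

Let $\delta=|t_*+\mathrm i\phi_*|$. The kernel $\mathcal P$ is positive, has mass $2\pi$ over a period, and is at most $Ct_*/(t_*^2+u^2)$ for $|u|\le3\pi/2$. It follows that $g$ is bounded, $\int_0^\pi|g'|\le\pi$, and
$$g(\phi)=\begin{cases}O(\phi/\delta),&\phi\le\delta/2,\\ \pi/2+O(\phi+\delta/\phi),&2\delta\le\phi\le1,\\ O(\pi-\phi),&\phi\text{ near }\pi.\end{cases}$$
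Therefore
$$\int\vartheta\mathcal J\,d\sigma=\frac12\int_\delta^1\vartheta(2\cos\phi)\frac{d\phi}\phi+O(1).$$

In the variable $\tau=N\mu((2\cos\phi,\infty))\asymp N\phi^3$ we have $d\phi/\phi=d\tau/(3\tau)+O(d\phi)$. Since $\delta^2\asymp|z_*-2|$, we also have $ci\le N\delta^3\le Ci(\log N)^{3/2}$. So the last display equals $\frac16\sum_{k\in\mathcal I(i)}c_k/Q_k+O(\log\log N)$. Substitute this in (4.14). ∎

Combining the two lemmas with (3.1), we have for every rank $i$
$$\beta\,\mathbb EU_i=-\beta NC_V+\beta q_i\log N-\frac13\sum_{k\in\mathcal I(i)}\frac{\beta q_iq_k+c_k}{\hat Q_k}+O((\log N)^{2/3}).$$
Interpolate linearly from $\mathbf q$ to $\mathbf q'$. The total charge stays equal to $N$, and the derivative of $\log Z$ is $\beta(e'-e)\,\mathbb E(U_j-U_i)$. Along the path each $\hat Q_k\asymp\hat k$ changes by $O(1)$. Hence the sums $\sum q_k/\hat Q_k$ and $\sum c_k/\hat Q_k$ change by $O(1)$.

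Both $q_i$ and $q_j$ have average $(e+e')/2$ along the path. The terms in $C_V$ and $\log N$ therefore cancel, and what remains is $\Psi_i-\Psi_j$. ∎

### 4.6 Proof of Theorem 2.1

From now on the word is random. Theorem 3.2 holds along every admissible sequence of words, and hence uniformly in the word. To identify the type of the edge, it therefore suffices to identify the first $N^\alpha$ charges.

We use one counting principle repeatedly. Suppose every word in a set $\mathcal A$ admits at least $u$ chosen exchanges, each multiplying $Z$ by at least $R$. Suppose no word is the result of more than $v$ chosen exchanges. Summing $Z$ over the results gives
$$\mathrm{Prob}(\mathcal A)\le\frac v{uR}.\tag{4.15}$$

Let
$$\Sigma^{(a)}=\sum_{k\le n/2,\ q_k>e_a}\frac1k,$$
so that $\Sigma^{(S)}=0$. Fix $a\ge2$ and apply Theorem 3.3 with $e=e_1$ and $e'=e_a$. The function $\kappa$ is decreasing and $\kappa(e_a)>0$. So there is $\kappa_0>0$, which we take independent of $a$, such that
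$$\Psi_i\ge\kappa_0\log(N/i)-C\Sigma^{(a)}-C\qquad(i\le n/2).$$

At least $n_1/2$ particles of charge $e_1$ have $\hat j\ge n_1/4$, and for these $|\Psi_j|\le C\epsilon_0\log N+C$. Exchange rank $i$ with any of them. By (4.15) with $v=n$, for each fixed $\epsilon\ge\epsilon_0$,
$$\mathrm{Prob}\big(q_i=e_a,\ \Sigma^{(a)}\le\epsilon\log N\big)\le(i/N)^{\kappa_0}N^{C_1\epsilon}.\tag{4.16}$$
The constants $\kappa_0$ and $C_1$ depend only on $\beta$ and the charges.

Put $C_2=(C_1+1)/\kappa_0$. The sum of (4.16) over $i\le N^{1-C_2\epsilon}$, with weights $1/i$, is $O(N^{-\epsilon})$. The remaining ranks have total weight at most $C_2\epsilon\log N+C$. By Markov's inequality, outside an event of vanishing probability,
$$\Sigma^{(a)}\le\epsilon\log N\quad\Longrightarrow\quad\Sigma^{(a-1)}\le(C_2+2)\epsilon\log N.$$
Descending from $a=S$, we find that with probability tending to one
$$\Sigma^{(a)}\le\epsilon_1\log N\ \text{ for all }a,\qquad\epsilon_1=(C_2+2)^S\epsilon_0.\tag{4.17}$$

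By (4.16), the probability that some $i\le N^\alpha$ has $q_i\ne e_1$ is at most
$$o(1)+SN^{\alpha-(1-\alpha)\kappa_0+C_1\epsilon_1}.$$
This tends to zero when $\alpha$ and $\epsilon_0$ are small. ∎

### 4.7 Proof of Theorem 2.2

Call the two species light and heavy, and let $\Sigma_i=\sum_{k\in\mathcal I(i),\,q_k=e_1}1/\hat k$. Since $\kappa_1>\kappa_2>0$, (3.1) gives
$$\kappa_2\log(N/\hat i)-C\le\Psi_i\le\kappa_2\log(N/\hat i)+C\Sigma_i+C,\qquad\Psi_i\le\kappa_1\log(N/\hat i)+C.\tag{4.18}$$

**Part 1.** Divide each half into blocks $J\le\hat k<2J$, with $J=1,2,4,\dots$. Call a block *rich* if it contains at least $J^{1-\kappa_2}N^{\epsilon/2}$ light particles. Some block is rich, since otherwise $L\le CN^{\max(1-\kappa_2,0)+\epsilon/2}\log N$.

Select, by a fixed rule, a rich block with the largest $J$. It has at most $J$ ranks, so $J^{\kappa_2}\ge N^{\epsilon/2}$. For $j$ in this block, maximality gives
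$$\Sigma_j\le1+N^{\epsilon/2}\sum_{l\ge1}(2^lJ)^{-\kappa_2}\le C.$$
By Theorem 3.3 and (4.18), exchanging a heavy particle of rank $i\le n/2$ with a light one in this block multiplies $Z$ by at least $(J/i)^{\kappa_2}N^{-o(1)}$.

Apply (4.15) with $v=J$, separately for each of the $O(\log N)$ possible blocks. We get
$$\mathrm{Prob}(q_i=e_2)\le i^{\kappa_2}N^{-\epsilon/2+o(1)}.$$
The sum over $i\le N^\alpha$ tends to zero for small $\alpha$.

**Part 2.** We may assume $\kappa_2<1$, since otherwise $L=0$. At least $cN$ heavy particles have $\hat j\ge n/4$, and for these $\Psi_j=O(1)$. Exchange a light particle of rank $i$ with any of them. By (4.15) with $v=L$,
$$\mathrm{Prob}(q_i=e_1,\ \Sigma_i\le1)\le\frac LN\Big(\frac N{\hat i}\Big)^{\kappa_2}N^{o(1)}.\tag{4.19}$$

Let $\mathcal E$ be the event that $\Sigma_i\le1$ for all $i$. If $\mathcal E$ fails, choose $i$ with $\Sigma_i>1$ and $\hat i$ maximal. Every $k\in\mathcal I(i)$ has $\Sigma_k\le1$, so
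$$\sum_k\hat k^{-1}1\{q_k=e_1,\ \Sigma_k\le1\}>1.$$
By (4.19) this sum has mean at most $N^{-\epsilon+o(1)}$. Thus $\mathrm{Prob}(\mathcal E)\to1$. Summing (4.19) again,
$$\mathbb E\big[1_{\mathcal E}\,\#\{i:\hat i\le I,\ q_i=e_1\}\big]\le L(I/N)^{1-\kappa_2}N^{o(1)}.\tag{4.20}$$
For $I=N^\alpha$ with $\alpha$ small, this tends to zero. ∎

### 4.8 Proof of Theorem 2.3

For a deterministic rank $I$ between $N^c$ and $N^{1-c}$, Theorem 3.1(3) gives $2-x_I\asymp(I/N)^{2/3}$ with probability tending to one. So it is enough to find the ranks of the two particles.

**Part 1.** Here $\epsilon_0$ in (4.17) may be taken arbitrarily small. Thus, for any $\delta>0$, with probability tending to one,
$$\Psi_i\ge\kappa_1\log(N/i)-\delta\log N\quad\text{for all }i\le n/2.$$
Each species has at least $cN$ particles with $\hat j\ge cN$, and for these $\Psi_j=O(1)$. Exchanging as in (4.16), the probability of a heavy particle among the first $I$ is at most
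$$o(1)+I(I/N)^{\kappa_1}N^{\delta+o(1)}.$$

Conversely, suppose the first $I\le n/2$ particles are light. Exchange any rank $i\in[I/2,I]$ with any heavy particle having $\hat j\ge cN$. By (4.18) this multiplies $Z$ by at least $(I/N)^{\kappa_1}N^{-o(1)}$. The new word determines $i$, so we may take $u=cIN$ and $v=n$ in (4.15). The event therefore has probability at most $I^{-1}(N/I)^{\kappa_1}N^{o(1)}$.

The first heavy particle thus has rank $N^{\kappa_1/(1+\kappa_1)+o(1)}$.

**Part 2.** Let $I_*=NL^{-1/(1-\kappa_2)}$, and fix small $\delta,\delta'>0$. By (4.20), with probability tending to one, no light particle has rank below $I_*N^{-\delta}$. Also by (4.20), with probability tending to one, at least $L/2$ light particles have $\hat j>N^{1-\delta'}$. For these, $\Psi_j\le C\delta'\log N$.

Suppose in addition that the first $I=\lfloor I_*N^\delta\rfloor$ particles are heavy. Exchange any of them with any of these light particles. Again the new word determines $i$. By (4.15) and (4.18), this event has probability at most
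$$\frac n{IL}\Big(\frac IN\Big)^{\kappa_2}N^{C\delta'+o(1)}=N^{-\delta(1-\kappa_2)+C\delta'+o(1)}.$$
This tends to zero when $\delta'$ is small compared with $\delta$. The first light particle thus has rank $I_*N^{o(1)}$. ∎

### 4.9 Proof of Corollary 2.4

By [13, Theorem 2.1], an even value of $L$ has probability proportional to $(2X)^L/(L!\,M!)$. The ratio of the probabilities of $L+2$ and $L$ is therefore
$$\frac{2X^2(N-L)}{(L+1)(L+2)}.$$
It follows that, in probability, $L=N^{\min(1/2+\xi,1)+o(1)}$ if $\xi>-1/2$, and $L\le N^{o(1)}$ otherwise.

Given $L$, the ensemble is the one defined by (1.1). Theorems 2.2 and 2.3 hold along arbitrary sequences of populations, so they apply after averaging over $L$. The threshold is $N^{1-\kappa_2}=N^{2/3}$. Substituting $y=\sqrt{N/2}\,x$ gives the three statements. ∎
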